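\documentclass{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\card}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\FT}[2]{\langle #1,#2\rangle}
\newcommand{\dom}{\preccurlyeq}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\CC}{\mathbf{C}}
\DeclareMathOperator{\Prob}{P}
\DeclareMathOperator{\EE}{\mathbf{E}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ker}{Ker}
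\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cent}{C}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ask}{ask}
\DeclareMathOperator{\tr}{tr}

\title{Knuth duality for commutators and probabilistically soluble groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  \small
  We extend Knuth duality from bilinear maps to the commutator maps of
  arbitrary finite groups and apply it to probabilistic laws.
  Let $w$ be a multilinear commutator word in $n\ge 2$ variables.
  We show that a finite group in which $w$ holds with probability at
  least~$\varepsilon$ has a characteristic soluble subgroup whose index is
  bounded in terms of $w$ and~$\varepsilon$ and whose derived length is bounded
  in terms of $w$ alone.
  We also show that $w$ is a law as soon as it holds with probability greater
  than $1-3/2^{n+1}$.
  This answers questions of Larsen and Shalev and of Dixon for all multilinear
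  commutator words.
\end{abstract}

{\small\noindent\textit{2020 Mathematics Subject Classification.}
20P05, 20D10, 20F12, 20C15, 20E26

\noindent\textit{Keywords.}
Knuth duality, commuting probability, word maps, probabilistic identities,
soluble groups\par}

\tableofcontents

\section{Introduction}
\label{s:intro}

\paragraph{Commuting probabilities.}
Given a group word $w = w(x_1,\dotsc,x_n)$ and a finite group~$G$, let
$\Prob_w(G)$ be the proportion of those $n$-tuples in $G$ on which $w$ takes
the value $1$. The best understood case is that of the commutator, where
\begin{equation}
  \label{eq:cp}
  \Prob_{[x,y]}(G) = \frac{\#\Irr(G)}{\card G}.
  \tag{$\star$}
\end{equation}
Two classical theorems describe what happens when this number is large.
If it exceeds $5/8$, then $G$ is abelian~\cite{Gus73}.
If it is at least $\varepsilon>0$, then, by a theorem of
P.\,M.~Neumann~\cite{Neu89}, $G$ has a nilpotent subgroup of class at most $2$
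whose index is bounded in terms of $\varepsilon$.
Extraspecial groups show that the subgroup cannot be required to be abelian.

\paragraph{Probabilistic laws.}
Both theorems have led to well-known questions on arbitrary non-trivial
words~$w$.
Dixon~\cite{Dix02} asked whether there is always a \textit{gap}: is
$\Prob_w(G)$ bounded away from $1$ as $G$ ranges over the finite groups in
which $w$ is not a law?
Larsen and Shalev~\cite{LS16} asked whether the finite $d$-generator groups
with $\Prob_w(G)\ge\varepsilon$ satisfy a common non-trivial law, and they
posed a similar problem for finitely generated residually finite groups.

Natural test cases are the multilinear commutator words, obtained by nesting
commutators in distinct variables. They include the words
$\gamma_n = [x_1,\dotsc,x_n]$ which define nilpotency and the words $\delta_k$
which define solubility.
For $\gamma_n$, boundedly generated groups were treated by Shalev~\cite{Sha18}
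and by Martino, Tointon, Valiunas, and Ventura~\cite{MTVV21}.
With no bound on the number of generators, Eberhard and
Shumyatsky~\cite{ES24} proved an analogue of Neumann's theorem for $\gamma_3$;
their proof uses the structure of biased multilinear maps~\cite{Ebe21}.
For general words, there are results which restrict the non-abelian
composition factors of $G$; see \cite{Bor17,LS18}. These give no
information on soluble groups.

Much less is known for $\delta_k$.
Delizia, Jezernik, Moravec, and Nicotera~\cite{DJMN20} established a gap for
the metabelian word $\delta_2 = [[x_1,x_2],[x_3,x_4]]$.
To our knowledge, no gap was known for $\delta_k$ with $k\ge 3$, and it was
not known whether $\Prob_{\delta_2}(G)\ge\varepsilon$ bounds the derived length
of $G$, even for $p$-groups.

\paragraph{Knuth duality.}
Let $M\xrightarrow{\theta}\Hom(V,W)$ be a linear family of maps between finite
modules and let $\ask(\theta)$ be the average size of their kernels.
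Building on work of Knuth~\cite{Knu65}, Rossmann~\cite[\S\S 4--5]{Ros20}
studied operations which permute the roles of $M$, $V$, and $W^*$, and he
showed that they change $\ask(\theta)$ only by trivial factors.
One of them, denoted by $\bullet$, passes to characters of $W$; it accounts for
the duality between conjugacy classes and characters in work of O'Brien and
Voll~\cite{OV15}.
Another, denoted by $\circ$, interchanges $M$ and $V$.

We apply this idea to a map which is not bilinear, namely the commutator map
of an arbitrary finite group $G$.
The three modules are replaced by two conjugation-invariant probability
measures $\mu$ and $\nu$ on $G$ and by the set $\Irr(G)$.
In \S\ref{s:duality}, we consider the quantity
\begin{equation}
  \label{eq:triple}
  \sum_{a,b\in G}\mu(a)\,\nu(b)\,\frac{\chi([a,b])}{\chi(1)}
  \qquad(\chi\in\Irr(G)).
  \tag{$\dagger$}
\end{equation}
For fixed $\mu$ and $\chi$, it is a convex combination of the Fourier
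coefficients of $\nu$. By duality, the same is true with $\mu$ and $\nu$
interchanged.
Inequalities between Fourier coefficients can therefore be substituted into any
entry of an iterated commutator (Theorem~\ref{thm:substitution}).
Our upper bounds for $\Prob_w(G)$ all rest on this principle.

\paragraph{Solubility and gaps.}
Let $w$ be a multilinear commutator word of weight $n\ge 2$ and height $h$
(see \S\ref{ss:words}).
Our main result, Theorem~\ref{thm:main}, is an analogue of Neumann's theorem
for $w$. It asserts that every finite group $G$ with
$\Prob_w(G)\ge\varepsilon$ has a characteristic soluble subgroup $R$ with
\begin{equation}
  \label{eq:main}
  \log\card{G:R}\le (2/\varepsilon)^{C_h}
  \quad\text{and}\quad
  \operatorname{dl}(R)\le h(h+5)/2,
  \tag{$\ddagger$}
\end{equation}
where $C_h$ only depends on $h$.
This answers the question of Larsen and Shalev for $w$, and the resulting law
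does not depend on the number of generators.
For $w=\delta_h$, we show that the bound for the derived length cannot be
lowered below $2h$ (Proposition~\ref{prop:lower}); we do not determine its
optimal value.

We also answer Dixon's question for $w$: either $w$ is a law in $G$ or
$\Prob_w(G)\le 1-3/2^{n+1}$ (Theorem~\ref{thm:gap}).
As a function of $n$, this bound is optimal.
As a consequence, a residually finite group in which $w$ holds with positive
probability has a subgroup of finite index in which $w$ is a law
(Theorem~\ref{thm:resfin}); finite generation is not needed.
Finally, in \S\ref{ss:further}, we extend our main result to words such as
$[x^2,y^2]$. We do not settle either question for arbitrary words.
Our proofs are independent of the classification of finite simple groups.

\subsection*{\textit{Notation}}

Except in \S\ref{ss:resfin}, $G$ and all other groups in which words are
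evaluated are finite.
We write $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$, so that
\begin{equation}
  \label{eq:comm}
  [ab,c]=[a,c]^b\,[b,c] \quad\text{and}\quad [c,ab]=[c,b]\,[c,a]^b.
\end{equation}
The derived series of $G$ is $G=G^{(0)}\ge G'=G^{(1)}\ge\dotsb$ and
$\operatorname{dl}(G)$ is the derived length.
We let $\Irr(G)$ be the set of irreducible complex characters of $G$.
The symbol $\EE$ denotes an expected value, and $\log$ is the natural
logarithm.

\section{Central measures}
\label{s:measures}

\subsection{Fourier coefficients}
\label{ss:fourier}

A \textbf{measure} on $G$ will always mean a probability measure.
It is \textbf{central} if it is invariant under conjugation.
The \textbf{Fourier coefficients} of a central measure $\mu$ are the numbers
\[
  \FT\mu\chi=\sum_{g\in G}\mu(g)\frac{\chi(g)}{\chi(1)}
  \qquad(\chi\in\Irr(G));
\]
they have absolute value at most $1$.
By Schur's lemma, $\sum_g\mu(g)g\in\CC G$ acts as the scalar $\FT\mu\chi$ on
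the $\chi$-isotypic component of any $\CC G$-module.
We call $\mu$ \textbf{positive} if it is central and all of its Fourier
coefficients are real and non-negative.

Let $\omega_N$ be the uniform measure on a normal subgroup $N$ of $G$, regarded
as a measure on~$G$. Then $\FT{\omega_N}\chi=1$ if $N\le\Ker(\chi)$, and
$\FT{\omega_N}\chi=0$ otherwise. Thus, $\omega_N$ is positive.

\begin{lemma}
  \label{lem:inversion}
  Let $\mu$ be a central measure on $G$.
  \begin{enumerate}
  \item\label{lem:inversion1}
    $\mu(1)=\sum_{\chi\in\Irr(G)}\frac{\chi(1)^2}{\card G}\FT\mu\chi$.
    The right-hand side is a convex combination of the Fourier coefficients
    of $\mu$.
  \item\label{lem:inversion2}
    If $\mu$ is positive and $B\le A\le G$, then
    $\mu(B)\ge\mu(A)/\card{A:B}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The indicator function of $\{1\}$ is $\card G^{-1}\sum_\chi\chi(1)\chi$.
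  Since $\sum_g\mu(g)\chi(gb)=\FT\mu\chi\chi(b)$, each subgroup $B$ satisfies
  \[
    \frac{\mu(B)}{\card B}
    =\sum_{\chi\in\Irr(G)}\frac{\chi(1)}{\card G}\,\FT\mu\chi\, m_B(\chi),
  \]
  where $m_B(\chi)$ is the dimension of the space of $B$-fixed vectors in a
  module affording $\chi$.
  Part~\ref{lem:inversion1} is the case $B=1$.
  Part~\ref{lem:inversion2} follows from $m_B(\chi)\ge m_A(\chi)$.
\end{proof}

Given measures $\mu$ and $\nu$ on $G$, let $[\mu,\nu]$ be the distribution of
$[a,b]$, where $a$ and $b$ are independent with distributions $\mu$ and $\nu$.
If $\mu$ and $\nu$ are central, then so is $[\mu,\nu]$.
The following goes back to Frobenius.

\begin{lemma}
  \label{lem:frobenius}
  Let $L$ be a normal subgroup of $G$, let $\chi\in\Irr(G)$, and let $\tau$ be
  an irreducible constituent of $\chi|_L$.
  Then $\FT{[\omega_L,\omega_L]}\chi=\tau(1)^{-2}$.
\end{lemma}
\begin{proof}
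  By Schur's lemma, $\EE_{b\in L}\tau(a^{-1}a^b)=\card{\tau(a)}^2/\tau(1)$
  for $a\in L$. The average of $\tau([a,b])/\tau(1)$ over $L\times L$ is
  therefore $\tau(1)^{-2}$.
  By Clifford's theorem, $\chi|_L/\chi(1)$ is the average of the
  $G$-conjugates of $\tau/\tau(1)$.
\end{proof}

\subsection{Words}
\label{ss:words}

A single variable is a \textbf{multilinear commutator word} of \textbf{height}
$0$. If $v$ and $v'$ are multilinear commutator words of heights $h$ and $h'$
in disjoint sets of variables, then $[v,v']$ is a multilinear commutator word
of height $1+\max(h,h')$.
The \textbf{weight} of such a word is its number of variables.
We let $\delta_0=x_1$ and
\[
  \delta_{k+1}=\bigl[\delta_k(x_1,\dotsc,x_{2^k}),\,
  \delta_k(x_{2^k+1},\dotsc,x_{2^{k+1}})\bigr],
\]
so that $\delta_k$ has height $k$ and weight $2^k$.
Let $w(G)$ be the subgroup generated by the values of a word $w$ in $G$.
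Then $[v,v'](G)=[v(G),v'(G)]$ for $v$ and $v'$ as above; in particular,
$\delta_k(G)=G^{(k)}$.

For any word $w$ and measure $\mu$, let $w(\mu)$ be the distribution of the
value of $w$ on independent elements with distribution $\mu$.
If $\mu$ is central, then so is $w(\mu)$.
For a normal subgroup $N$ of $G$, we have
\[
  \Prob_w(N)=w(\omega_N)(1)
  \quad\text{and}\quad
  \Prob_w(G)\le\Prob_w(G/N).
\]

\section{Knuth duality for commutators}
\label{s:duality}

In the notation of \S\ref{s:measures}, the quantity \eqref{eq:triple} is
$\FT{[\mu,\nu]}\chi$. We now describe its dependence on each of the two
measures.

\begin{prop}
  \label{prop:duality}
  Let $\mu$ be a central measure on $G$ and let $\chi\in\Irr(G)$.
  There is a probability distribution $\pi=\pi_{\mu,\chi}$ on $\Irr(G)$ such
  that for every central measure $\nu$ on $G$,
  \[
    \overline{\FT{[\nu,\mu]}\chi}
    =\FT{[\mu,\nu]}\chi
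    =\sum_{\psi\in\Irr(G)}\pi(\psi)\FT\nu\psi.
  \]
\end{prop}
\begin{proof}
  The first equality holds since $[b,a]=[a,b]^{-1}$.

  Let $\rho$ be a unitary matrix representation affording $\chi$.
  Let $E$ be the space of complex $\chi(1)\times\chi(1)$ matrices, with inner
  product $(X\mid Y)=\tr(\bar Y^{\top}X)/\chi(1)$.
  The rule $X.b=\rho(b)^{-1}X\rho(b)$ defines a unitary action of $G$ on $E$,
  and
  \[
    \frac{\chi([a,b])}{\chi(1)}=\bigl(\rho(a).b\mid\rho(a)\bigr)
    \qquad(a,b\in G).
  \]
  The space $E$ is the orthogonal sum of its isotypic components $E_\psi$,
  where $\psi\in\Irr(G)$. Let $\rho(a)_\psi$ be the component of $\rho(a)$ in
  $E_\psi$. As $\sum_b\nu(b)b$ acts on $E_\psi$ as $\FT\nu\psi$,
  \[
    \sum_{b\in G}\nu(b)\frac{\chi([a,b])}{\chi(1)}
    =\sum_{\psi\in\Irr(G)}\norm{\rho(a)_\psi}^2\,\FT\nu\psi.
  \]
  We may thus take $\pi(\psi)=\sum_a\mu(a)\norm{\rho(a)_\psi}^2$.
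  These numbers sum to $1$ since $\norm{\rho(a)}=1$ for all $a\in G$.
\end{proof}

\begin{cor}
  \label{cor:positive}
  If $\mu$ is central and $\nu$ is positive, then $[\mu,\nu]$ and $[\nu,\mu]$
  are positive.
  In particular, $w(\nu)$ is positive for each multilinear commutator word $w$.
  \qed
\end{cor}

\begin{rem}[Groups of class two]
  Suppose that $G'$ is contained in the centre $Z$ of $G$.
  Let $V=G/Z$ and $W=G'$.
  Commutation defines a homomorphism $V\xrightarrow{\theta}\Hom(V,W)$, a module
  representation in the sense of \cite{Ros20}.
  Each $\chi\in\Irr(G)$ lies over a unique character $\lambda$ of $W$, and
  $\FT{[\omega_G,\omega_G]}\chi=\card{\Ker(\lambda\theta^\bullet)}/\card V$.
  Lemma~\ref{lem:inversion}\ref{lem:inversion1} for $[\omega_G,\omega_G]$ then
  becomes the identity $\ask(\theta)=\ask(\theta^\bullet)$ of
  \cite[Thm~5.2]{Ros20}.
  The first equality in Proposition~\ref{prop:duality} plays the role of the
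  operation $\circ$.
\end{rem}

\section{Effects of Knuth duality on word probabilities}
\label{s:effects}

\subsection{Domination}

A \textbf{gauge} is a concave non-decreasing function $f\colon[0,1]\to[0,1]$.
Composites of gauges are gauges.
Our main examples are the functions
\[
  f_c(t)=1-c+ct\qquad(0\le c\le1).
\]
They satisfy $f_c(f_{c'}(t))=f_{cc'}(t)$, and $f_c\ge f_{c'}$ whenever
$c\le c'$.

\begin{defn}
  Let $\mu$ and $\mu'$ be central measures on $G$ and let $f$ be a gauge.
  We say that $\mu'$ \textbf{$f$-dominates} $\mu$, written $\mu\dom_f\mu'$, if
  $\mu'$ is positive and
  \[
    \card{\FT\mu\chi}\le f\bigl(\FT{\mu'}\chi\bigr)
    \quad\text{for all }\chi\in\Irr(G).
  \]
  We omit the subscript if $f$ is the identity.
\end{defn}

If $\mu\dom_f\mu'\dom_{f'}\mu''$, then $\mu''$ dominates $\mu$ with gauge
$t\mapsto f(f'(t))$.
If $L\le N$ are normal subgroups of $G$, then $\omega_N\dom\omega_L$.

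\begin{thm}
  \label{thm:substitution}
  Let $\mu\dom_f\mu'$ and $\nu\dom_{f'}\nu'$. Then:
  \begin{enumerate}
  \item\label{thm:substitution1}
    $\mu(1)\le f(\mu'(1))$.
  \item\label{thm:substitution2}
    $[\mu',\nu']$ dominates $[\mu,\nu]$ with gauge $t\mapsto f'(f(t))$.
  \end{enumerate}
\end{thm}
\begin{proof}
  Part~\ref{thm:substitution1} follows from
  Lemma~\ref{lem:inversion}\ref{lem:inversion1} and Jensen's inequality.
  For~\ref{thm:substitution2}, note that $[\mu,\nu']$ and $[\mu',\nu']$ are
  positive by Corollary~\ref{cor:positive}.
  Let $\chi\in\Irr(G)$ and $\pi=\pi_{\mu,\chi}$.
  By Proposition~\ref{prop:duality} and Jensen's inequality,
  \[
    \card{\FT{[\mu,\nu]}\chi}
    \le\sum_\psi\pi(\psi)f'\bigl(\FT{\nu'}\psi\bigr)
    \le f'\bigl(\FT{[\mu,\nu']}\chi\bigr).
  \]
  We now interchange the two entries and repeat the argument with
  $\pi_{\nu',\chi}$ in place of $\pi$. This gives
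  \[
    \FT{[\mu,\nu']}\chi=\FT{[\nu',\mu]}\chi
    \le f\bigl(\FT{[\nu',\mu']}\chi\bigr)
    =f\bigl(\FT{[\mu',\nu']}\chi\bigr).
  \]
  The claim follows since $f'$ is non-decreasing.
\end{proof}

\begin{rem}
  Corollary~\ref{cor:positive} and Theorem~\ref{thm:substitution} are
  non-abelian counterparts of the positivity and monotonicity properties of the
  bias of a multilinear map; see Lovett~\cite{Lov19} and
  Eberhard~\cite[\S 2]{Ebe21}.
\end{rem}

\subsection{Descent to a normal subgroup}

For a real number $D>1$, let
\[
  G[D]=\bigcap_{\substack{\chi\in\Irr(G)\\\chi(1)<D}}\Ker(\chi).
\]
This is a characteristic subgroup of $G$, and $G[2]=G'$.
The idea of separating characters according to their degrees is familiar from
Gowers's work on quasirandom groups~\cite{Gow08}.

\begin{lemma}
  \label{lem:small}
  Let $D>1$ and $c=1-D^{-2}$.
  Then $[\omega_G,\omega_G]\dom_{f_c}\omega_{G[D]}$.
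\end{lemma}
\begin{proof}
  Let $\chi\in\Irr(G)$. By Lemma~\ref{lem:frobenius},
  $\FT{[\omega_G,\omega_G]}\chi=\chi(1)^{-2}$.
  This is at most $1=f_c(1)$.
  If $G[D]\not\le\Ker(\chi)$, then it is at most $D^{-2}=f_c(0)$.
\end{proof}

We may thus trade the innermost layer of commutators in $\delta_k$ for a
passage to $G[D]$.

\begin{prop}
  \label{prop:descent}
  Let $k\ge1$ and $D>1$. Then
  \[
    1-\Prob_{\delta_k}(G)\ge
    (1-D^{-2})^{2^{k-1}}\bigl(1-\Prob_{\delta_{k-1}}(G[D])\bigr).
  \]
  In particular,
  $\Prob_{\delta_{k-1}}(G[D])\ge\Prob_{\delta_k}(G)-2^{k-1}D^{-2}$.
\end{prop}
\begin{proof}
  Let $c=(1-D^{-2})^{2^{k-1}}$.
  We apply Lemma~\ref{lem:small} to each of the $2^{k-1}$ entries of
  $\delta_{k-1}$. Repeated use of
  Theorem~\ref{thm:substitution}\ref{thm:substitution2} then yields
  \[
    \delta_k(\omega_G)=\delta_{k-1}([\omega_G,\omega_G])
    \dom_{f_c}\delta_{k-1}(\omega_{G[D]}).
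  \]
  By Theorem~\ref{thm:substitution}\ref{thm:substitution1},
  $\Prob_{\delta_k}(G)\le1-c+c\Prob_{\delta_{k-1}}(G[D])$.
  This is the first claim. The second follows from
  $1-c\le2^{k-1}D^{-2}$.
\end{proof}

\subsection{Reduction to derived words}

\begin{prop}
  \label{prop:height}
  Let $w$ be a multilinear commutator word of height at most $h$.
  Then $w(\omega_G)\dom\delta_h(\omega_G)$.
  In particular, $\Prob_w(G)\le\Prob_{\delta_h}(G)$.
\end{prop}
\begin{proof}
  Every positive measure dominates $\omega_G$.
  By Corollary~\ref{cor:positive}, this settles the case that $w$ is a variable.
  Otherwise, $w=[v,v']$, where $v$ and $v'$ have height at most $h-1$.
  Now use induction on $h$ and Theorem~\ref{thm:substitution}.
\end{proof}

\section{Probabilistic laws I: gaps}
\label{s:gaps}

\subsection{Commutators of two normal subgroups}

\begin{lemma}
  \label{lem:MN}
  Let $M$ and $N$ be normal subgroups of $G$.
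  Then $[\omega_M,\omega_N]\dom_{f_{1/2}}\omega_{[M,N]}$.
\end{lemma}
\begin{proof}
  Let $\chi\in\Irr(G)$ and $t=\FT{[\omega_M,\omega_N]}\chi\in[0,1]$.
  Assuming that $t>1/2$, we have to show that $[M,N]\le\Ker(\chi)$.

  Let $L=M\cap N$, so that $[M,N]\le L$, and let $\tau$ be an irreducible
  constituent of $\chi|_L$.
  By Theorem~\ref{thm:substitution}, each of $[\omega_L,\omega_L]$,
  $[\omega_L,\omega_N]$, and $[\omega_M,\omega_L]$ dominates
  $[\omega_M,\omega_N]$.
  Lemma~\ref{lem:frobenius} gives $t\le\tau(1)^{-2}$, whence $\tau$ is linear.
  By Clifford's theorem, every central measure $\kappa$ on $G$ which is
  supported on $L$ now satisfies
  \begin{equation}
    \label{eq:clifford}
    \FT\kappa\chi=\sum_{a\in L}\kappa(a)\tau(a).
  \end{equation}
  In particular,
  \[
    t\le\FT{[\omega_L,\omega_N]}\chi
    =\EE_{b\in N}\EE_{a\in L}\overline{\tau(a)}\,\tau(a^b).
  \]
  The right-hand side is the proportion of elements of $N$ which fix $\tau$.
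  These form a subgroup, so $t>1/2$ implies that $N$ fixes $\tau$.
  By symmetry, so does $M$.

  By \eqref{eq:comm}, the function $\beta(a,b)=\tau([a,b])$ on $M\times N$ is
  therefore a homomorphism in each argument.
  By \eqref{eq:clifford}, $t$ is the average of $\beta$. This is the proportion
  of those $b\in N$ for which $\beta(\,\cdot\,,b)$ is trivial.
  These elements again form a subgroup, so $\beta=1$.
  Hence, $\tau$ and its $G$-conjugates are trivial on $[M,N]$, and
  $[M,N]\le\Ker(\chi)$.
\end{proof}

\subsection{Dixon's question}

\begin{thm}
  \label{thm:gap}
  Let $w$ be a multilinear commutator word of weight $n\ge2$ which is not a law
  in $G$. Then
  \[
    \Prob_w(G)\le1-\frac3{2^{n+1}}.
  \]
  If $w=\delta_k$, then even $\Prob_w(G)\le1-\frac12(3/4)^{n-1}$.
\end{thm}
\begin{proof}
  Let $c(1)=1$ and $c(n)=3/2^n$ for $n\ge2$.
  We show by induction that each multilinear commutator word $w$ of weight
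  $n\ge1$ satisfies
  \begin{equation}
    \label{eq:gapdom}
    w(\omega_G)\dom_{f_{c(n)}}\omega_{w(G)}.
  \end{equation}
  This is trivial for $n=1$. For $n=2$, it is Lemma~\ref{lem:small} with $D=2$.
  Let $n\ge3$ and write $w=[v,v']$, where $v$ and $v'$ have weights $r$ and
  $s$.
  By induction, Theorem~\ref{thm:substitution}\ref{thm:substitution2}, and
  Lemma~\ref{lem:MN},
  \[
    w(\omega_G)\dom_{f_{c(r)c(s)}}[\omega_{v(G)},\omega_{v'(G)}]
    \dom_{f_{1/2}}\omega_{w(G)}.
  \]
  We have $c(j)\ge2^{1-j}$ for all $j$, and one of $r$ and $s$ is at least $2$.
  Thus, $c(r)c(s)/2\ge c(n)$ and \eqref{eq:gapdom} follows.

  If $w(G)\ne1$, then Theorem~\ref{thm:substitution}\ref{thm:substitution1}
  gives $\Prob_w(G)\le f_{c(n)}(1/\card{w(G)})\le1-c(n)/2$.
  Finally, $k$ applications of Proposition~\ref{prop:descent} with $D=2$ show
  that
  \[
    1-\Prob_{\delta_k}(G)\ge(3/4)^{2^k-1}\bigl(1-1/\card{G^{(k)}}\bigr).
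    \qedhere
  \]
\end{proof}

For $n=2$, we recover the bound $5/8$.
For $w=\gamma_n$, the bound is known; cf.\ \cite{MTVV21}.

\begin{ex}[Optimality]
  \quad
  \begin{enumerate}
  \item
    Let $G$ be dihedral of order $2^{n+1}$.
    Then $[g_1,\dotsc,g_n]\ne1$ if and only if $g_1$ and $g_2$ generate $G$ and
    $g_3,\dotsc,g_n$ are reflections.
    Hence, $\Prob_{\gamma_n}(G)=1-3/2^{n+1}$.
  \item
    Let $k\ge 1$ and $n=2^k$, and let $G$ be the group of upper unitriangular
    $(n+1)\times(n+1)$ matrices over $\FF_2$.
    A value of $\delta_j$ vanishes on the first $2^j-1$ superdiagonals.
    Let $p_j$ be the probability that a given entry on the next superdiagonal
    is non-zero. Then $p_0=1/2$.
    Such an entry for $\delta_{j+1}$ has the form $ab+a'b'$, where
    $a,b,a',b'$ are independent entries of the same kind for $\delta_j$.
    Hence, $p_{j+1}=2p_j^2(1-p_j^2)$ and
    \[
      0<1-\Prob_{\delta_k}(G)=p_k\le\tfrac12(3/4)^{n/2}.
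    \]
    The gap for $\delta_k$ is thus indeed exponentially small in the weight.
  \end{enumerate}
\end{ex}

\subsection{Gaps on cosets}

We will need a version of Theorem~\ref{thm:gap} in which the variables range
over cosets. The following lemma is a quantitative form of the known fact that
a multilinear commutator word which vanishes on a tuple of cosets of a normal
subgroup is a law in that subgroup; cf.~\cite{DMS15}.

\begin{lemma}
  \label{lem:coset}
  Let $w$ be a multilinear commutator word of weight $n$ and let $N$ be a normal
  subgroup of $G$.
  For cosets $X_1,\dotsc,X_n$ of $N$, let $q(X_1,\dotsc,X_n)$ be the proportion
  of elements of $X_1\times\dotsb\times X_n$ on which $w\ne1$.
  Then
  \[
    q(N,\dotsc,N)\le2^n\,q(X_1,\dotsc,X_n).
  \]
\end{lemma}
\begin{proof}
  It suffices to show that replacing one coset $X_i$ by $N$ at most doubles $q$.

  We call a random tuple of elements of $G$ \textit{invariant} if its
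  distribution is preserved by simultaneous conjugation by each element of $N$.
  A tuple of words in the entries of an invariant tuple is invariant.
  If two invariant random elements are always conjugate under $N$, then they
  have the same distribution.

  We say that a pair $(\mu,\lambda)$ of measures is \textit{linked} if there is
  an invariant random pair $(a,d)\in G\times N$ such that both $a$ and $ad$
  have distribution $\mu$ and $d$ has distribution $\lambda$.
  If $d\ne1$, then $a\ne1$ or $ad\ne1$. Hence, a linked pair satisfies
  \begin{equation}
    \label{eq:linked}
    1-\lambda(1)\le2(1-\mu(1)).
  \end{equation}

  Let $(\mu,\lambda)$ be linked by means of $(a,d)$.
  Let $z$ be an invariant random element with distribution $\nu$ which is
  independent of $(a,d)$. Then $(a,d,z)$ is invariant.
  We claim that both $([\mu,\nu],[\lambda,\nu])$ and
  $([\nu,\mu],[\nu,\lambda])$ are linked.
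  For the first pair, let $a'=[a,z]^d$ and $d'=[d,z]\in N$.
  Then $a'$ is $N$-conjugate to $[a,z]$, and $a'd'=[ad,z]$ by \eqref{eq:comm}.
  For the second pair, let $a'=[z,a]^d$ and $d'=[z,d]\in N$.
  Then $a'$ is $N$-conjugate to $[z,a]$, and $a'd'$ is $N$-conjugate to
  $d'a'=[z,ad]$.
  In both cases, $(a',d')$ has the required properties.

  The uniform measures on $X_i$ and on $N$ form a linked pair: take $a\in X_i$
  and $d\in N$ to be independent.
  The word $w$ arises from $x_i$ by repeatedly forming commutators with words in
  further variables, each variable being used once.
  When each $x_j$ is uniform on $X_j$, the values of the latter words are
  invariant and independent.
  By the claim, the distributions of $w$ before and after replacing $X_i$ by
  $N$ form a linked pair. Now apply \eqref{eq:linked}.
\end{proof}

\begin{cor}
  \label{cor:decay}
  Let $w$ be a multilinear commutator word of weight $n$ which is not a law in
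  the normal subgroup $N$ of $G$.
  Then $\Prob_w(G)\le(1-4^{-n})\Prob_w(G/N)$.
\end{cor}
\begin{proof}
  We have $q(N,\dotsc,N)\ge2^{-n}$. This is clear for $n=1$ and follows from
  Theorem~\ref{thm:gap} otherwise.
  By Lemma~\ref{lem:coset}, the equation $w=1$ holds with probability at most
  $1-4^{-n}$ on each tuple of cosets of $N$.
  It has no solutions on such a tuple unless the tuple is a solution in $G/N$.
\end{proof}

For $w=\gamma_n$, the sharper inequality
$\Prob_w(G)\le\Prob_w(N)\Prob_w(G/N)$ is due to Gallagher~\cite{Gal70} (for
$n=2$) and to Martino et al.~\cite{MTVV21}.

\subsection{Residually finite groups}
\label{ss:resfin}

For a residually finite group $\Gamma$, let $\Prob_w(\Gamma)$ be the infimum of
$\Prob_w(\Gamma/N)$ over all normal subgroups $N$ of finite index.
As in \cite{LS16}, we call $w$ a \textbf{probabilistic identity} of $\Gamma$ if
$\Prob_w(\Gamma)>0$.
The following extends results of L\'evai and Pyber~\cite{LP00} for $[x,y]$ and
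of Shalev~\cite{Sha18} and Martino et al.~\cite{MTVV21} for $\gamma_n$.

\begin{thm}
  \label{thm:resfin}
  A multilinear commutator word $w$ is a probabilistic identity of a residually
  finite group $\Gamma$ if and only if $w$ is a law in some subgroup of finite
  index of $\Gamma$.
\end{thm}
\begin{proof}
  Let $n$ be the weight of $w$.
  If $w$ is a law in a subgroup of index $m$, then $\Prob_w(\Gamma)\ge m^{-n}$.
  Conversely, let $\Prob_w(\Gamma)>0$.
  Choose a normal subgroup $N$ of finite index with
  $(1-4^{-n})\Prob_w(\Gamma/N)<\Prob_w(\Gamma)$.
  Let $M\le N$ be normal and of finite index in $\Gamma$.
  As $\Prob_w(\Gamma/M)\ge\Prob_w(\Gamma)$, Corollary~\ref{cor:decay} shows that
  $w$ is a law in $N/M$.
  These subgroups $M$ intersect trivially, so $w(N)=1$.
\end{proof}

The same proof, using open normal subgroups, applies to profinite groups.

\section{Probabilistic laws II: solubility}
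\label{s:soluble}

The index in Theorem~\ref{thm:resfin} cannot be bounded in terms of $w$ and
$\Prob_w(\Gamma)$, even for $w=[x,y]$.
In this section, we obtain uniform bounds by weakening the law that the
subgroup is required to satisfy.

\subsection{Three ingredients}

We use the following two known results.

\begin{thm}[{Jordan, Schur; see \cite[\S 36]{CR62}}]
  \label{thm:jordan}
  Every finite subgroup of $\GL_d(\CC)$ has an abelian normal subgroup of index
  at most $(\sqrt{8d}+1)^{2d^2}$.
\end{thm}

\begin{thm}[Khukhro and Makarenko~\cite{KM07}; Klyachko and Mel'nikova~\cite{KM09}]
  \label{thm:KM}
  Let $w$ be a multilinear commutator word of weight $n$ which is a law in a
  normal subgroup $H$ of $G$.
  Then $w$ is a law in a characteristic subgroup $R$ of $G$ such that
  $\log_2\card{G:R}\le F(\log_2\card{G:H})$, where $F$ is the $(n-1)$-fold
  iterate of the polynomial $X(X+1)$.
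\end{thm}

Our third ingredient concerns subdirect products of groups of bounded order.
Note that the law in its conclusion does not depend on that bound.

\begin{lemma}
  \label{lem:subdirect}
  Let $w$ be a multilinear commutator word of weight $n$ and let $m\ge 1$.
  Suppose that the normal subgroups of index at most $m$ of $G$ intersect
  trivially and that $\Prob_w(G)\ge\varepsilon>0$.
  Then $w$ is a law in a normal subgroup $K$ of $G$ with
  \[
    \log\card{G:K}\le4^n\log(1/\varepsilon)\log m.
  \]
\end{lemma}
\begin{proof}
  Let $K_0=G$. Suppose that a normal subgroup $K_i$ has been defined and that
  $w(K_i)\ne1$. Choose a normal subgroup $J$ of index at most $m$ of $G$ which
  does not contain $w(K_i)$, and let $K_{i+1}=K_i\cap J$.
  Then $w$ is not a law in $K_i/K_{i+1}$.
  Whenever $K_i$ is defined, $\card{G:K_i}\le m^i$ and, by
  Corollary~\ref{cor:decay},
  \[
    \varepsilon\le\Prob_w(G/K_i)\le(1-4^{-n})^i\le\exp(-i/4^n).
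  \]
  The process therefore stops at some $i\le4^n\log(1/\varepsilon)$, and we take
  $K=K_i$.
\end{proof}

\subsection{Neumann's theorem for multilinear commutator words}

\begin{thm}
  \label{thm:main}
  For each $h\ge0$, there is a constant $C_h$ with the following property.
  Let $w$ be a multilinear commutator word of height $h$ and let $G$ be a finite
  group with $\Prob_w(G)\ge\varepsilon>0$.
  Then $G$ has a characteristic soluble subgroup $R$ such that
  \[
    \log\card{G:R}\le(2/\varepsilon)^{C_h}
    \quad\text{and}\quad
    \operatorname{dl}(R)\le\frac{h(h+5)}2.
  \]
\end{thm}
\begin{proof}
  By Proposition~\ref{prop:height}, we may assume that $w=\delta_h$.
  Write $\ell_h=h(h+5)/2$, so that $\ell_0=0$ and $\ell_h=\ell_{h-1}+h+2$.
  We proceed by induction on $h$.
  If $h=0$, then $\card G\le1/\varepsilon$ and we take $R=1$.

  Let $h\ge1$. We call a non-negative number \textit{small} if it is at most
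  $(2/\varepsilon)^C$, where $C$ only depends on $h$.
  As $2/\varepsilon\ge2$, sums and products of two small numbers are small.
  Let
  \[
    D=(2^h/\varepsilon)^{1/2}\quad\text{and}\quad A=G[D].
  \]
  We treat $A$ and $G/A$ separately and then combine the results.

  \medskip\noindent\textit{The subgroup $A$.}
  By Proposition~\ref{prop:descent},
  $\Prob_{\delta_{h-1}}(A)\ge\varepsilon/2$.
  By induction, $A$ has a characteristic subgroup $S$ such that
  $\operatorname{dl}(S)\le\ell_{h-1}$ and $\log\card{A:S}$ is small.
  Note that $S$ is normal in $G$.

  \medskip\noindent\textit{The quotient $G/A$.}
  Let $m=(\sqrt{8D}+1)^{2D^2}$, so that $\log m$ is small.
  Let $\chi\in\Irr(G)$ with $\chi(1)<D$.
  By Theorem~\ref{thm:jordan}, there is a normal subgroup $J_\chi$ of index at
  most $m$ of $G$ with $J_\chi'\le\Ker(\chi)$.
  Let $B$ be the intersection of these subgroups $J_\chi$. Then $B'\le A$.
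  Since $\Prob_{\delta_h}(G/B)\ge\varepsilon$, Lemma~\ref{lem:subdirect}
  applies to $G/B$.
  We obtain a normal subgroup $K$ of $G$ such that $\log\card{G:K}$ is small
  and $K^{(h)}\le B$. Hence, $K^{(h+1)}\le A$.

  \medskip\noindent\textit{Conclusion.}
  Let $T=\Cent_G(A/S)$, a normal subgroup of $G$.
  The group $G/T$ acts faithfully on $A/S$, and $A/S$ is generated by at most
  $\log_2\card{A:S}$ elements.
  Thus, $\log_2\card{G:T}\le(\log_2\card{A:S})^2$.
  Let $H=K\cap T$. Then $H$ is normal in $G$ and $\log\card{G:H}$ is small.
  Moreover, $H^{(h+1)}\le A\cap T$ and therefore
  \[
    H^{(h+2)}\le[A,T]\le S.
  \]
  Hence, $\operatorname{dl}(H)\le h+2+\ell_{h-1}=\ell_h$.
  It remains to apply Theorem~\ref{thm:KM} to $H$ and the word
  $\delta_{\ell_h}$.
\end{proof}

\begin{cor}
  \label{cor:law}
  Let $w$ be a multilinear commutator word and let $0<\varepsilon\le 1$.
  There is a non-trivial word which is a law in every finite group $G$ with
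  $\Prob_w(G)\ge\varepsilon$.
\end{cor}
\begin{proof}
  Let $h$ be the height of $w$, let $\ell=h(h+5)/2$, and let
  $e=\lfloor\exp((2/\varepsilon)^{C_h})\rfloor!$.
  By Theorem~\ref{thm:main}, we may take
  $\delta_\ell(x_1^e,\dotsc,x_{2^\ell}^e)$.
\end{proof}

\begin{rem}
  If $G$ has a subgroup of index $m$ and derived length at most $\ell$, then
  $\Prob_{\delta_\ell}(G)\ge m^{-2^\ell}$.
  Theorem~\ref{thm:main} thus yields a characterisation: the members of a
  family of finite groups have soluble subgroups of bounded index and bounded
  derived length if and only if $\Prob_w$ is bounded away from zero on the
  family for some multilinear commutator word $w$.
\end{rem}

\subsection{Example: towers of Heisenberg groups}

The following shows that the loss of derived length in Theorem~\ref{thm:main}
is unavoidable and that it grows with the height.

\begin{prop}
  \label{prop:lower}
  Let $k,m\ge1$. There is a finite soluble group $G$ such that
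  $\Prob_{\delta_k}(G)\ge3^{1-2^k}$ and every subgroup of index at most $m$ of
  $G$ has derived length at least $2k$.
\end{prop}
\begin{proof}
  Fix $m$ and let $G_0=1$. Let $p_k=2$ for odd $k$ and $p_k=3$ for even $k$.
  For $k\ge1$, we construct a soluble group $G_k$ with a central subgroup $Z_k$
  of order $p_k$ such that
  \begin{enumerate}[label=(\alph*)]
  \item\label{tower1} $\Prob_{\delta_k}(G_k)\ge3^{1-2^k}$ and
  \item\label{tower2} $Z_k\le K^{(2k-1)}$ for each subgroup $K$ of index at most
    $m$ of $G_k$.
  \end{enumerate}

  \noindent\textit{Construction.}
  Write $p=p_k$ and choose a finite $\FF_pG_{k-1}$-module $V$ with
  $\card V>m$.
  If $k\ge2$, let $z_0$ generate $Z_{k-1}$; we then further require $z_0-1$ to
  be invertible on $V$.
  As $z_0$ is central and of prime order different from $p$, a sufficiently
  large direct power of $(z_0-1)\FF_pG_{k-1}$ has these properties.
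  Let $A$ be the set $V\times V^*\times\FF_p$ with the multiplication
  \[
    (x,\lambda,t)(x',\lambda',t')=(x+x',\,\lambda+\lambda',\,t+t'+\lambda'(x)).
  \]
  The group $G_{k-1}$ acts on $A$ via its actions on $V$ and $V^*$.
  Let $G_k=A\rtimes G_{k-1}$ and $Z_k=\{(0,0,t):t\in\FF_p\}$.
  Commutation in $A$ induces a non-degenerate alternating form on
  $W=A/Z_k=V\oplus V^*$.

  \medskip\noindent\textit{Proof of \ref{tower1}.}
  The measure $\nu=\delta_{k-1}(\omega_{G_k})$ is positive, and
  $\nu(A)=\Prob_{\delta_{k-1}}(G_{k-1})$.
  For $a\in A$, we have $\card{A:\Cent_A(a)}\le p\le3$.
  By Lemma~\ref{lem:inversion}\ref{lem:inversion2},
  \[
    \Prob_{\delta_k}(G_k)\ge\sum_{a\in A}\nu(a)\,\nu(\Cent_A(a))
    \ge\tfrac13\Prob_{\delta_{k-1}}(G_{k-1})^2.
  \]
  Since $\Prob_{\delta_0}(G_0)=1$, \ref{tower1} follows by induction.

  \medskip\noindent\textit{Proof of \ref{tower2}.}
  Let $U$ be the image of $K\cap A$ in $W$.
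  As $\card{W:U}\le m<\card V$, the subspace $U$ is not totally isotropic.
  Hence, each subgroup of $A$ with image $U$ has derived subgroup $Z_k$.
  This proves \ref{tower2} for $k=1$.

  Let $k\ge2$ and $Y=K^{(2k-3)}$.
  By induction, applied to the image of $K$ in $G_{k-1}$, some $z\in Y$ maps to
  $z_0$. The element $z$ normalises $K\cap A$, and $z-1$ is invertible on $W$.
  Thus, $U(z-1)=U$.
  Since $[K\cap A,z]\le Y\cap A$, the image of $Y\cap A$ is $U$.
  Since $[Y\cap A,z]\le Y'\cap A$, so is the image of $Y'\cap A$.
  We conclude that $Z_k=(Y'\cap A)'\le K^{(2k-1)}$.
\end{proof}

\begin{qu}
  Does Theorem~\ref{thm:main} remain true, for some bound on $\card{G:R}$ in
  terms of $h$ and $\varepsilon$, if $h(h+5)/2$ is replaced by $2h$?
\end{qu}

For $h=1$, the answer is positive by Neumann's theorem and
Theorem~\ref{thm:KM}.

\subsection{Further words}
\label{ss:further}

So far, we have only used affine gauges.
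The gauges $t\mapsto t^\alpha$ allow us to go beyond multilinear commutators.

\begin{defn}
  A word $w$ is \textbf{controlled} if there are $k\ge0$ and $\alpha\in(0,1]$
  such that for every finite group $G$, the measure $\delta_k(\omega_G)$
  dominates $w(\omega_G)$ with gauge $t\mapsto t^\alpha$.
  We call $(k,\alpha)$ a \textbf{type} of $w$.
\end{defn}

By Proposition~\ref{prop:height}, multilinear commutator words are controlled,
and we are free to increase $k$ in a type.
The character identities in the next proof are classical; cf.~\cite{PS14}.

\begin{prop}
  Let $a$ and $b$ be words which do not involve the variable $x$.
  \begin{enumerate}
  \item\label{ctrl1} $xaxb$ is controlled.
  \item\label{ctrl2} If $a$ is controlled, then so is $x^{-1}axb$.
  \item\label{ctrl3} If $v$ and $v'$ are controlled words in disjoint sets of
    variables, then $[v,v']$ is controlled.
  \end{enumerate}
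\end{prop}
\begin{proof}
  Let $\chi\in\Irr(G)$. All variables are uniform on $G$ and independent.
  \begin{enumerate}
  \item
    Let $\iota\in\{0,\pm1\}$ be the Frobenius--Schur indicator of $\chi$.
    As $xaxb=(xa)^2a^{-1}b$, we have
    $\EE_x\chi(xaxb)=\iota\,\chi(a^{-1}b)/\chi(1)$.
    The Fourier coefficient of $(xaxb)(\omega_G)$ at $\chi$ thus has absolute
    value at most $1/\chi(1)$.
    By Lemma~\ref{lem:frobenius}, $xaxb$ has type $(1,1/2)$.
  \item
    Let $a$ have type $(k,\alpha)$ and let $w=x^{-1}axb$.
    We have $\EE_x\chi(w)=\chi(a)\chi(b)/\chi(1)$.
    By the Cauchy--Schwarz inequality and Theorem~\ref{thm:substitution},
    \[
      \card{\FT{w(\omega_G)}\chi}^2
      \le\EE\frac{\card{\chi(a)}^2}{\chi(1)^2}
      =\FT{[a(\omega_G),\omega_G]}\chi
      \le\FT{\delta_{k+1}(\omega_G)}\chi^\alpha.
    \]
    Hence, $w$ has type $(k+1,\alpha/2)$.
  \item
    If $v$ and $v'$ have types $(k,\alpha)$ and $(k,\alpha')$, then $[v,v']$
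    has type $(k+1,\alpha\alpha')$ by Theorem~\ref{thm:substitution}.
    \qedhere
  \end{enumerate}
\end{proof}

\begin{cor}
  Let $w$ be a controlled word of type $(k,\alpha)$ and let
  $\Prob_w(G)\ge\varepsilon>0$.
  Then $G$ has a characteristic soluble subgroup $R$ with
  $\log\card{G:R}\le(2\varepsilon^{-1/\alpha})^{C_k}$ and
  $\operatorname{dl}(R)\le k(k+5)/2$.
\end{cor}
\begin{proof}
  By Theorem~\ref{thm:substitution}\ref{thm:substitution1},
  $\Prob_{\delta_k}(G)\ge\varepsilon^{1/\alpha}$.
  Now apply Theorem~\ref{thm:main}.
\end{proof}

For instance, this covers $[x^2,y^2]$ and $x^{-1}[y,z]\,x\,y^5z^7$.
Our arguments do not apply to the power words $x^e$ with $e\ge3$ or to the Engel
words $[x,y,\dotsc,y]$ in which $y$ is repeated.

\end{document}
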